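\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\scri}{\mathcal{I}^+}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Type I Collapse of a Yang-Mills Field with an Arbitrarily Large Mass Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that black hole formation in the spherically symmetric $SU(2)$
Einstein-Yang-Mills system can set in at finite mass, and that this mass can
be any sufficiently large number $L$. For each such $L$ we construct a smooth
one-parameter family of regular, asymptotically flat initial data with no net
colour charge and no trapped spheres. Subcritical solutions are future complete
and disperse, while the others form black holes of mass at least $L$. The
critical solution is an extremal Reissner-Nordstr\"om black hole, and the
near-critical lifetime diverges with exponent $1/2$. The families are special,
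and they use the electric part of the gauge field.
\end{abstract}

\maketitle

The threshold of black hole formation is probed by families of initial data
which disperse on one side of a critical parameter value and collapse on the
other. For a massless scalar field, simulations show the black hole mass
tending to zero at the threshold~\cite{matt}. Choptuik, Chmaj and
Bizo\'n~\cite{ccb} discovered numerically that the spherically symmetric
$SU(2)$ Einstein-Yang-Mills (EYM) equations also admit a ``Type I'' threshold,
at which the mass jumps to a finite value. In their purely magnetic model the
critical solution is the Bartnik-McKinnon soliton $X_1$~\cite{bk}. The gap is
close to its mass, $0.83$, and they conjectured that it is universal. Later
computations refined this picture~\cite{later}. For the general spherically
symmetric connection, however, $X_1$ has a second unstable mode, and
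Maliborski and Rinne~\cite{mr} found no mass gap for generic families. On the
rigorous side, small data are known to disperse~\cite{friedrich} and suitable
large data to form trapped surfaces~\cite{amy}, but we know of no theorem about
the threshold between the two.

Such theorems are rare in any model. The closest one is due to Kehle and
Unger~\cite{ku}, who proved that extremal Reissner-Nordstr\"om (RN) black holes
separate dispersal from collapse for charged Vlasov matter, as they do for thin
shells~\cite{proszynski}. They conjectured the same for a charged scalar field.
There extremal black holes are known to form~\cite{third}, but the threshold
has been explored only numerically~\cite{gp,mgm}. The extremal threshold for a
neutral scalar field with a Maxwell field is understood in detail~\cite{aku},
in a setting which has no regular centre and hence no dispersal. A local
threshold with naked singularities has been constructed in $2+1$
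dimensions~\cite{cr}.

In this letter we prove that the EYM equations have Type I thresholds, and that
every sufficiently large mass occurs as a gap. To our knowledge this is the
first proof of a threshold between dispersal and collapse for a pure field
theory in $3+1$ dimensions. We use the units of~\cite{ccb}. We say that a
solution {\em disperses} if it is future causally geodesically complete, has no
black hole, and has a smooth null infinity $\scri$ ending in a regular point
$i^+$, as Minkowski spacetime does.

{\em Theorem.}---For every sufficiently large $L$ there are $\delta>0$ and
smooth, spherically symmetric $SU(2)$ EYM data on $\mathbb{R}^3$, depending
smoothly on $M\in(L-\delta,L+\delta)$, with the following properties. The data
are asymptotically flat, the field strength is $O(r^{-3})$, the ADM mass is $M$
plus a constant, and $2m/r<1$ on every symmetry sphere.

(a) For $M<L$ the solution disperses.

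(b) For $M\ge L$ it forms a black hole of final mass $M$. At late times its
exterior is exactly RN with total charge $L$. In particular, the critical
solution $M=L$ is extremal.

(c) As $M\uparrow L$, the solution near $\scri$ is exactly static, with Bondi
mass $M$, for a retarded time
\begin{equation}
T=\pi\sqrt{2L^3}\,(L-M)^{-1/2}+O(1).
\label{LIFE}
\end{equation}

The geometric mechanism is that of~\cite{proszynski,ku}: an outgoing charged
shell at $r<L$ can reach infinity if its exterior is superextremal, and is
hidden behind a horizon otherwise. The difficulty is that a shell of
Yang-Mills waves, unlike a shell of particles, scatters off its own strong
field. The scattered waves run to the centre, where they could collapse. We
show that for a shell of suitable width and frequency this backscatter is
smaller than any power of $1/L$. We then attach a regular centre and a neutral
end. The layers are listed in Table~\ref{TAB}.

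\begin{table}[b]
\caption{Layers of the solution, in order of increasing retarded time.
Here $Q_0=\sqrt{L^2-1}$.}
\label{TAB}
\begin{ruledtabular}
\begin{tabular}{lll}
Layer & Potential $W$ & Electric charge $Q$\\
\hline
Far zone & $1\to0$ & $0\to Q_0$\\
Static zone (RN) & $0$ & $Q_0$\\
Charged shell & oscillates about $0$ & $Q_0\to0$\\
Core: kink & $0\to1$ & near $0$\\
Core: centre & near $1$ & near $0$
\end{tabular}
\end{ruledtabular}
\end{table}

We work in null coordinates, with $y=1/r$ and
\begin{equation}
ds^2=y^{-2}\left(-4G\,du\,dv+d\Omega^2\right).
\label{METRIC}
\end{equation}
The general spherically symmetric connection~\cite{witten,mr} can be written as
\begin{align*}
\mathcal{A}={}&-A\tau_3\,du+(W_1\tau_1+W_2\tau_2)\,d\vartheta\\
&+(\cot\vartheta\,\tau_3+W_1\tau_2-W_2\tau_1)\sin\vartheta\,d\varphi ,
\end{align*}
where $[\tau_i,\tau_j]=\epsilon_{ijk}\tau_k$. Put $W=W_1+iW_2$ and
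$D=\partial_u-iA$, and combine the magnetic and electric charges into
$Z=1-|W|^2+iQ$. The model of~\cite{ccb} has $W$ real and $A=Q=0$. With
coordinate subscripts denoting derivatives, the evolution equations are
\begin{align}
DW_v&=GZW,\qquad A_v=2GQ,\label{EW}\\
Q_v&=-2\Im(\bar WW_v),\label{EQ}\\
y_{uv}&=-Gy\,(2-6my+|Z|^2y^2),\label{EY}\\
(\ln G)_{uv}&=-2G\,(1-6my+3|Z|^2y^2),\label{EG}\\
m_v&=y_u|W_v|^2/G-|Z|^2y_v/2 .\label{EM}
\end{align}
The constraints are $C_1=\dots=C_5=0$, where
\begin{align*}
C_1&=y_uy_v/G+y^2(1-2my),\\
C_2&=G\,(y_v/G)_v-2y^3|W_v|^2,\\
C_3&=G\,(y_u/G)_u-2y^3|DW|^2,\\
C_4&=Q_u-2\Im(\bar WDW),\\
C_5&=m_u-y_v|DW|^2/G+|Z|^2y_u/2 .
\end{align*}
The first constraint defines the mass $m$. We have used it to eliminate
$y_uy_v$ from the usual Einstein equations $(rr_v)_u=G(|Z|^2-r^2)$ and
$(\ln r^3G)_{uv}=G(1-3|Z|^2/r^2)$. The resulting system is regular at $y=0$.

Equations (\ref{EW})--(\ref{EM}) have the form $X_v=F(X,P)$,
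$P_u=\tilde F(X,P)$, where $X=(W,y,y_u,\ln G,A,Q,m)$,
$P=(W_v,y_v,(\ln G)_v)$, and $\tilde F$ is affine in $P$. Pose smooth data on
two crossing null segments which span a closed rectangle. Picard iteration and
Gronwall's inequality give two standard facts, valid in all four quadrants.

(P1) The solution is unique. It exists in a strip around the ingoing segment,
and continues in $v$ while $X$ and $P$ stay bounded.

(P2) If it exists on the whole rectangle, it does so for all nearby data,
crossing points, and values of any smooth parameters in $F,\tilde F$. The
dependence is continuous in $C^\infty$, and smooth in parameters.

The constraints propagate. Indeed, the evolution equations give
$\partial_uC_2=\partial_vC_4=0$, and once $C_2=C_4=0$ they give
\begin{gather*}
\partial_vC_3=6Gy^2C_5,\qquad \partial_vC_5=|W_v|^2C_3/G,\\
\partial_vC_1=0,\qquad \partial_uC_1=y_vC_3/G-2y^3C_5 .
\end{gather*}
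In each rectangle we normalize the coordinates so that $y=-v$ on the outgoing
segment and $G$ is constant on the ingoing one. The free data are then $W$ on
both segments, $A$ on the ingoing one, and $m,Q$ at the crossing. The remaining
data follow from ordinary differential equations. By $C_1$ and $C_3$, $y$
vanishes on the line $v=0$, which is a smooth piece of $\scri$ as long as
$y_v<0$. Two rectangles sharing an outgoing cone join smoothly if their ingoing
data do, up to a change of $u$ and of gauge, because they then solve a single
characteristic problem. Flat spacetime is
\begin{equation}
W=1,\qquad y=\frac{-v}{1+uv},\qquad G=\frac{1}{(1+uv)^2},
\label{FLAT}
\end{equation}
with $A=Q=0$ and $t=u-1/v$.

The one global result that we import is Friedrich's
theorem~\cite{friedrich}. It states that smooth hyperboloidal EYM data which
are sufficiently close to those of a fixed Minkowskian hyperboloid, with
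trivial connection, have a future development which disperses. Smoothness and
closeness (in a fixed Sobolev norm) refer to the conformal data on the closed
ball. These are the conformal factor, rescaled metric and connection, their
derivatives, and the rescaled Weyl tensor. Near $\scri$ we take $y$ as the
conformal factor. By (\ref{EG}), the only component of the rescaled Weyl tensor
is then a multiple of $m-|Z|^2y/2$. Hence it suffices to control our variables
in $C^\infty$.

{\em The core.}---We first build the layers which return $W$ from $0$ to its
vacuum value. The constants obtained here do not depend on $L$.

{\em Lemma 1.} There are $m_1,v_*,\eta>0$ and an integer $n$ with the following
property. Let a smooth $W(y)$, $0\le y\le v_*$, with $\|W\|_{C^n}<\eta$, be
given on an outgoing cone $\Gamma_1$. Let $m=m_1$ and $Q=0$ on a sphere
$S_1\subset\Gamma_1$ with $0<y<\eta$. Then there is a solution to the future of
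$\Gamma_1$ which takes these data near and outside $S_1$, and has $W=0$ on an
initial piece of the ingoing cone from $S_1$. It is smooth up to $\scri$ and
reaches a hyperboloid $H$, with regular centre, to which Friedrich's theorem
applies. Every sphere of $\Gamma_1$ near $S_1$ bounds a spacelike ball with
$2m/r<1$ in this solution. Smooth dependence on parameters is preserved.

{\em Proof.} We first treat the limiting case in which $W=0$ on $\Gamma_1$ and
$S_1$ lies on $\scri$. Fix a smooth real $\omega(s)$ equal to $0$ near $s=0$
and to $1$ near $s=1$. On the ingoing segment $u=s\in[0,1]$ take $W=\omega$,
$A=0$ and $G=\epsilon$. Set
\[
m_1=\rho+\epsilon^{-1}\int_0^1\omega'^2\,ds,\qquad 0\le\rho\le1 .
\]
By $C_4$ and $C_5$, this segment ends with $m=\rho$ and $Q=0$.

Substitute $G=\epsilon\hat G$ and $m=\hat m/\epsilon$ in
(\ref{EW})--(\ref{EM}). The equations and data become smooth at $\epsilon=0$,
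where they do not involve $\rho$ and give $W=\omega(s)$. By (P1) this limiting
solution exists, with $y_v<0$, on some rectangle $[0,1]\times[-v_*,0]$. Fix
$R>2$ such that $y(1,-v_*)>1/R$. By (P2) the solution exists for small
$\epsilon$. On the cone $s=1$ we have $W(y)\to1$ in $C^\infty[0,1/R]$ as
$\epsilon\to0$.

Use this cone as the outgoing segment of a second rectangle,
$[0,1]\times[-1/R,0]$, with ingoing data $W=G=1$, $A=0$. As $\epsilon\to0$ the
free data tend to those of Schwarzschild spacetime of mass $\rho$. For $\rho=0$
the limit is (\ref{FLAT}), which is regular on the whole rectangle. Thus (P2)
applies for small $\rho$ and $\epsilon$. Let $H$ be the coordinate curve
$(2u-1)(-2/v-1)=1$. In flat spacetime it is the hyperboloid
$t=1+\sqrt{1+r^2}$, and its part within the rectangle covers $r\ge R$.

We now give $H$ a regular centre. Let $\nu$ and $e$ be its unit normal and
radial tangent. Put $\dot Z=\nu(Z)$, $\beta=\nu(r)$ and
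$\gamma=e(r)=(1-2m/r+\beta^2)^{1/2}$, and let a prime denote $d/dr$. The
identities $Z_v=-2\bar WW_v$ and $Z_u=-2W\overline{DW}$ show that, in the gauge
$W=(1-\Re Z)^{1/2}$, the covariant derivatives of $W$ are
\begin{align*}
D_\nu W&=-(\Re\dot Z+i\gamma\Im Z')/2W,\\
D_eW&=-(\gamma\Re Z'+i\Im\dot Z)/2W .
\end{align*}
Conversely, for any small $Z$ and $\dot Z$, these formulae define Yang-Mills
data obeying the Gauss constraint $e(Q)=-2\Im(\bar WD_\nu W)$. For any $\beta$,
the Einstein constraints then amount to an explicit formula for the radial
extrinsic curvature together with
\begin{equation}
m'=\frac{|\dot Z|^2+\gamma^2|Z'|^2-2\beta\Re(\dot Z\bar Z')}{4(1-\Re Z)}
+\frac{|Z|^2}{2r^2},
\label{HAM}
\end{equation}
which is linear in $m$.

Multiply $Z$, $\dot Z$ and $\beta-r$ by a fixed cutoff, equal to $0$ for
$r\le2R$ and to $1$ for $r\ge3R$, and integrate (\ref{HAM}) inwards. For fixed
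$\rho>0$ we have $m(2R)\to\rho$ as $\epsilon\to0$, so we may assume $m(2R)>0$.
For $r\le2R$ set $\dot Z=2\sqrt{m(2R)}\,\psi$, where $\psi$ is a fixed real
bump in $(R,2R)$ with $\int\psi^2dr=1$. Then $m=0$ for $r\le R$, and there the
data are exactly those of the flat hyperboloid.

The completed data tend to the Minkowskian ones when first $\epsilon\to0$ and
then $\rho\to0$. Fix $\rho$, and then $\epsilon$, so that Friedrich's theorem
applies and $2m/r<1$ on $H$ and in the second rectangle. This inequality also
holds on the first ingoing segment, where $y=0$. By (P2), all the conditions
used are open in the data on $\Gamma_1$ and in the position of $S_1$. This
provides $n$ and $\eta$.

For the ball, follow $H$ from the centre to $r=4R$. Continue, with $u$
decreasing and $v$ increasing, across the second rectangle, and then across
the first one close to its ingoing segment. \hfill$\square$

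{\em The charged shell.}---The RN solution with $W=0$ and $Q=Q_0=\sqrt{L^2-1}$
has $|Z|=L$ and $m=M-L^2y/2$. We pose its data on an outgoing cone $\Gamma_0$
which starts from a sphere $S_0$ of radius $2L/3$, that is, from
$v=v_0=-3/(2L)$. The shell is placed on the ingoing cone $\underline\Gamma$
through $S_0$. It is a thin, high-frequency pulse, in the spirit
of~\cite{pulse}. Put $h=L^{-1/3}$ and $\xi=M/L$. Use the coordinates
$s=u\in[0,1]$ and $x=L(v-v_0)\in[0,3/2]$, and in these coordinates write
\begin{gather*}
W=w/h,\qquad A=k/h,\qquad G=h^2e^\lambda,\\
y=Y/L,\qquad m=L\mu,\qquad Q=Lq .
\end{gather*}
With $\zeta=Z/L=iq-h|w|^2+h^3$, the evolution equations become
\begin{gather}
w_{sx}-\frac ih\Big(kw_x+\frac12k_xw\Big)=e^\lambda(h^2-|w|^2)w,\label{SW}\\
k_x=2e^\lambda q,\qquad q_x=-2h\Im(\bar ww_x),\label{SK}\\
Y_{sx}=-h^2e^\lambda Y(2-6\mu Y+|\zeta|^2Y^2),\label{SY}\\
\lambda_{sx}=-2h^2e^\lambda(1-6\mu Y+3|\zeta|^2Y^2),\label{SL}\\
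\mu_x=h^2e^{-\lambda}Y_s|w_x|^2-|\zeta|^2Y_x/2 .\label{SM}
\end{gather}

On $s=0$ we have $w=\lambda=0$ and $Y=3/2-x$. On $x=0$ we take $w=a\chi(s)$,
$k=b$ and $\lambda=0$. Here $a,b$ are constants, and $\chi$ is a fixed real
bump in $(0,1)$ with $\int\chi^2ds=1$. The other data on $x=0$ solve (\ref{SY})
and the constraints
\begin{gather*}
q_s=-2a^2b\chi^2,\qquad Y_{ss}=2h^2Y^3B,\\
\mu_s=Y_xB-|\zeta|^2Y_s/2,\qquad B=a^2(b^2\chi^2+h^2\chi'^2).
\end{gather*}
They start from $Y=3/2$, $Y_x=-1$, $q=\sqrt{1-h^6}$, $\mu=\xi-3/4$ and
$Y_s=h^2Y^2(1-2\mu Y)$. This problem is smooth in $(h,\xi,a,b)$. At $h=0$ its
values at $s=1$ are
\[
q=1-2a^2b,\qquad \mu=\xi-\tfrac34-a^2b^2 .
\]
Both vanish at $(\xi,a,b)=(1,1,\frac12)$, where
$\partial(q,\mu)/\partial(a,b)=1$. The implicit function theorem therefore
gives smooth $a(h,\xi)$ and $b(h,\xi)$ for which
\begin{equation}
Q=0,\quad m=m_1\quad\text{on } S_1=\{s=1,\ x=0\}.
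\label{MATCH}
\end{equation}
We fix this choice, and call the cone $s=1$ $\Gamma_1$.

{\em Lemma 2.} For small $h$, and $\xi$ near $1$, the solution exists on
$[0,1]\times[0,3/2]$ and has $Y_x=-1+O(h^2)$. On $\Gamma_1$,
$\|W(y)\|_{C^j}=O(h^K)$ for all $j$ and $K$, uniformly in $\xi$.

{\em Proof.} We construct an approximate solution, bound the error, and then
bound its derivatives. Constants $C$ are independent of $h$ and $\xi$.

Expand the data and the unknowns in powers of $h$. The leading terms are
$\lambda=O(h^2)$, $Y=3/2-x+O(h^2)$, and
\[
q_0=\int_s^1\chi^2,\quad k_0=b_0+2q_0x,\quad w_0=a_0\chi\sqrt{b_0/k_0}.
\]
At order $j$, equations (\ref{SK})--(\ref{SM}) give
$\lambda_j,Y_j,q_j,k_j,\mu_j$, in that order, by quadrature. Equation
(\ref{SW}) then prescribes $k_0\partial_xw_j+\frac12(\partial_xk_0)w_j$ as a
sum of terms, each of which contains an earlier $w_i$ or a derivative of one.
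Since $k_0\ge b_0>0$, every $w_j$ is smooth and vanishes for $s$ outside the
support of $\chi$.

Truncate at order $K\ge3$, and add $O(h^{K+1})$ functions of $s$ so that the
data are met exactly. The result, marked by $\circ$, has bounded derivatives
and solves (\ref{SW})--(\ref{SM}) up to $O(h^K)$. Also $w^\circ=0$ on
$\Gamma_1$. Let $c(s)=q(s,0)$ and $\kappa=b+2c(s)x$. Because $w_0$ is real,
$q^\circ=c+O(h^2)$, and hence
\begin{equation}
|k^\circ-\kappa|+|k^\circ_x-\kappa_x|\le Ch^2 .
\label{SEP}
\end{equation}

A direct Gronwall estimate of the error would fail because of the factor $1/h$
in (\ref{SW}). We use instead the operator
\[
\mathcal{L}=\partial_s\partial_x-\frac ih\,(\kappa\,\partial_x+c),
\]
whose Riemann function is explicit. For a source at $(s',x')$ it is
$\mathcal{R}=e^{i\theta}\phi(z)$, where $\phi(z)=e^{iz}J_0(z)$ and
\[
\theta=\frac1h\int_{s'}^s\kappa(\tilde s,x')\,d\tilde s,\qquad
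z=\frac{x-x'}{h}\int_{s'}^sc(\tilde s)\,d\tilde s .
\]
Indeed, $\mathcal{R}=1$ on $s=s'$, and $\mathcal{R}_s=i\kappa\mathcal{R}/h$ on
$x=x'$. Moreover, Bessel's equation gives
\[
\mathcal{L}\mathcal{R}=\frac ch\,e^{i\theta}
\left[z\phi''+(1-2iz)\phi'-i\phi\right]=0 .
\]
Since $|\mathcal{R}|\le1$, any $g$ which vanishes on $s=0$ and $x=0$ satisfies
\begin{equation}
|g(s,x)|\le\int_0^x\!\!\int_0^s|\mathcal{L}g|\,ds'dx' ,
\label{GREEN}
\end{equation}
with no loss in $h$.

Let $\Delta$ denote the exact minus the approximate solution. Let $E(x)$ be
$h^{K-1}$ plus the supremum over $[0,1]\times[0,x]$ of
\[
|\Delta w|+|\Delta Y|+|\Delta Y_s|+|\Delta\mu|
+h^{-1}\big(|\Delta k|+|\Delta\lambda|\big).
\]
Suppose that $E\le h$ and $|\Delta w_x|\le1$ up to some $x$. From (\ref{SK}),
\[
\Delta q_x=-2h\Im\big(\bar w^\circ\Delta w_x+\overline{\Delta w}\,w_x\big)
+O(h^K).
\]
Integrating the first term by parts gives $|\Delta q|\le ChE$, and therefore
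$|\Delta k_x|\le ChE$. Integrating (\ref{SY}) and (\ref{SL}) in $s$ gives
$|\Delta Y_x|+|\Delta\lambda_x|\le ChE$. In particular, (\ref{SEP}) also holds
with $k$ in place of $k^\circ$.

Next, $f=\mathcal{L}\Delta w$ is equal to
\begin{multline*}
\frac ih\Big[(k-\kappa)\Delta w_x+\tfrac12(k-\kappa)_x\Delta w
+w^\circ_x\Delta k+\tfrac12w^\circ\Delta k_x\Big]\\
+\Delta\big[e^\lambda(h^2-|w|^2)w\big]+O(h^K),
\end{multline*}
so $|f|\le C(E+h|\Delta w_x|)$. We can also write
\[
(\partial_s-i\kappa/h)\,\Delta w_x=ic\,\Delta w/h+f .
\]
As $\kappa$ is real, Gronwall's inequality in $s$ gives $|\Delta w_x|\le CE/h$.
Hence $|f|\le CE$. Equations (\ref{SY}) and (\ref{SM}) now give
$|\Delta Y_{sx}|+|\Delta\mu_x|\le CE$. Integrating these bounds in $x$, and
using (\ref{GREEN}) for $\Delta w$, we obtain
\[
E(x)\le h^{K-1}+C\int_0^xE(x')\,dx' .
\]
Thus $E\le Ch^{K-1}$ and $|\Delta w_x|\le Ch^{K-2}$. For small $h$ this
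improves both assumptions. By (P1) the solution exists on the whole rectangle,
and $w=O(h^{K-1})$ on $\Gamma_1$ for every $K$.

Finally, every $x$-derivative of $X$ and $P$ is bounded by some power of $1/h$.
If this holds up to order $j$, the equation for $X_x$ gives it for $X$ at order
$j+1$. Differentiating the equation for $P_s$ and integrating then gives it for
$P$, since the only coefficient of the top derivative is the imaginary $ik/h$.
The interpolation inequality
$\|w\|_{C^j}^2\le C\|w\|_{C^0}\|w\|_{C^{2j}}$ now shows that each $x$-derivative
of $w$ on $\Gamma_1$ is smaller than any power of $h$. Passing from $w(x)$ to
$W(y)$ costs only a fixed power of $1/h$ at each order. \hfill$\square$

{\em Avoiding trapped spheres.}---Extend $\underline\Gamma$ to the past of
$S_0$, with $W=0$, as far as $r=3L$. Let $\Gamma_-$ be the outgoing cone from
that sphere. The region to the future of $\underline\Gamma$ between $\Gamma_-$
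and $\Gamma_0$ is RN, and is our static zone. For $M\ge L$, a slice which
crossed $r=L$ in this zone would contain a sphere with $2m/r\ge1$. We therefore
cross it just to the past of $\underline\Gamma$, inside a weak ingoing wave.

Extend the data on $\Gamma_0$ by $W=\exp[-1/(v_0-v)]$ for $v<v_0$. By (P1) and
(P2), the solution extends to a strip $v_0-\sigma\le v\le v_0$ between
$\Gamma_-$ and $\Gamma_1$, for all $M$ near $L$. If $\sigma$ is small enough,
depending on $L$, the $C^n$ norm of $W$ on the lengthened $\Gamma_1$ is still
$O(L^{-n-1})$, by Lemma 2. The $y$-interval has length of order $1/L$, so
Seeley's linear operator~\cite{seeley} extends $W$ smoothly to $[0,v_*]$ at the
cost of a factor $CL^n$. For large $L$ the extension has norm less than $\eta$.
In view of (\ref{MATCH}), Lemma 1 attaches the core. From now on $L$ is fixed.

We claim that $2m/r<1$ on the half-strip $v_0-\sigma\le v\le v_0-\sigma/2$, if
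first $\sigma$ and then $\delta$ are small. By $C_1$ it suffices to show that
$y_u>0>y_v$. On $\underline\Gamma$, $y_u$ is a positive constant for $u\le0$,
and it is nondecreasing by $C_3$. So $y_u>0$ in a thin strip. For $u\ge0$,
Lemma 2 likewise gives $y_v<0$.

For $u\le0$, take first $M=L$. On $\underline\Gamma$ we then have $y_v\le0$,
with equality only at the value $u=u_*$ where $r=L$. By $C_2$, $y_v/G$ is
nondecreasing in $v$. Hence $y_v<0$ at a point $(u,v)$ with $v<v_0$, unless
$u=u_*$ and $W$ vanishes on $\{u_*\}\times[v,v_0]$. In that case regard the
first equation in (\ref{EW}) as linear in $W$. It has zero data on this segment
and on $\underline\Gamma$, so $W=0$ on $[u_*,0]\times[v,v_0]$. This contradicts
the data on $\Gamma_0$. The claim therefore holds for $M=L$, and by compactness
for nearby $M$.

{\em The far zone.}---It remains to cancel the charges at infinity. We do this
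with an earlier outgoing wave, constructed backwards from $\scri$ so that it
sends nothing into the static zone. Take new coordinates, with $\Gamma_-$ as
the outgoing segment $u=0$ and $\scri$ as the ingoing one. On $\scri$, for
$-1\le u\le0$, prescribe $G=1$, $A=0$ and
\[
W=\omega(-u)\exp\left[\tfrac32iQ_0\big(1-\omega(-u)\big)\right].
\]
Then $2\int\Im(\bar WW_u)\,du=Q_0$. By $C_4$ and $C_5$, the values on $\scri$ at
$u=-1$ are $W=1$, $Q=0$ and
\[
m=M_\infty=M+\int_{-1}^0|W_u|^2du ,
\]
where the integral does not depend on $M$. By (P1) the solution exists in a
strip along this part of $\scri$. It is RN near $\Gamma_-$.

Now relabel the cone $u=-1$ as $u=0$, normalize $v$ on it, and prescribe
$W=G=1$, $A=0$ on $\scri$ for all $u\le0$. To reach spatial infinity, rescale:
\[
u=\tilde u/\tau,\quad v=\tau\tilde v,\quad y=\tau\tilde y,\quad
A=\tau\tilde A .
\]
The equations keep their form, except that $y$ becomes $\tau\tilde y$ inside
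the parentheses of (\ref{EY}) and (\ref{EG}), and the right side of (\ref{EM})
gains a factor $\tau$. The data, such as $W(0,\tau\tilde v)$, are smooth in
$\tau$. At $\tau=0$ the solution is (\ref{FLAT}), with $m=M_\infty$ decoupled,
and it is regular on $[-2,0]^2$. By (P2) it exists there for small $\tau$ and
is smooth in $(\tau,M)$. By uniqueness, the solutions for different $\tau>0$
agree on overlaps. Together they cover the part of $uv\le2$ in which $|v|$ is
small.

Consider the curve $uv=1$, which is $t=0$ in flat spacetime. Its point
$v=-\tau$ corresponds to $\tilde u=\tilde v=-1$, where $1/r=\tau/2+O(\tau^2)$.
So all rescaled fields on this curve are smooth functions of $1/r$, and take
their flat values at $1/r=0$. It follows that
\[
g_{rr}=1+O(r^{-1}),\qquad Z=O(r^{-1}),\qquad m\to M_\infty .
\]
The extrinsic curvature is $O(r^{-2})$ and the field strength is $O(r^{-3})$,
with the corresponding bounds on all derivatives. This is an asymptotically
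flat end, of ADM mass $M_\infty$, with $|W|\to1$ and $Q\to0$.

{\em Dispersal and collapse.}---We can now prove the theorem. Choose the
initial slice $\Sigma$ as a smooth spacelike curve in the $(u,v)$ plane, as
follows. It starts as a ball from Lemma 1 and runs through the half-strip until
$r>2L$. It then crosses $\underline\Gamma$ into the static zone, crosses
$\Gamma_-$ at very large $r$, and ends on $uv=1$. On each piece $2m/r<1$, and
the induced data depend smoothly on $M$.

Let $M<L$. In superextremal RN every outgoing cone reaches $\scri$. So the
static zone contains all of $\Gamma_0$, and the whole rectangle of Lemma 2 is
attached to it. The far zone, static zone, shell and core cover the region
between $\Sigma$ and $H$, smoothly up to $\scri$. Friedrich's theorem covers
the future of $H$. Every outgoing ray reaches $\scri$, so there is no black
hole.

A causal geodesic could be incomplete only by reaching $\scri$ below $H$ in
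finite affine time. There write the $(u,v)$ part of the metric as
$-\alpha\,du\,dV$, where $V=-1/v$ and $\alpha=4Gv^2/y^2$ is smooth and positive
up to $v=0$. With dots now denoting affine derivatives and $J$ the angular
momentum,
\[
(\alpha\dot V)^{\textstyle\cdot}=\alpha_u\dot u\dot V-2r_uJ^2/r^3 .
\]
The normalization of the geodesic bounds $\dot u\dot V$, and $C_1$ bounds
$r_u$. Hence $V$ stays finite for finite affine time. This proves (a).

Let $M\ge L$, with $\delta$ so small that $r_+=M+\sqrt{M^2-L^2}<2L$. The
development contains the RN region to the future of $\underline\Gamma$, from
$\Gamma_-$ up to and including the horizon $r=r_+$. In particular it has a
future complete $\scri$ with final Bondi mass $M$. Since $y_u>0$ on $\Sigma$,
$C_3$ shows that $r$ decreases along every ingoing ray of the maximal
development. An ingoing ray inside the horizon cone has either crossed that
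cone or started on a compact part of $\Sigma$. So $r$ is bounded inside the
cone, and no signal from there reaches infinity. This proves (b).

Finally, for $M<L$ the Bondi time between $\Gamma_-$ and $\Gamma_0$ is
\[
T=\int_{2L/3}^{3L}\frac{2r^2\,dr}{(r-M)^2+L^2-M^2}
=\frac{2\pi L^2}{\sqrt{L^2-M^2}}+O(1).
\]
This is (\ref{LIFE}), and the proof is complete. \hfill$\square$

{\em Comparison with the soliton threshold.}---The gap found in~\cite{ccb} is
tied to the mass of $X_1$, and the lifetime there grows logarithmically. Here
the gap takes a continuum of values and the lifetime obeys a power law. The
exponent $1/2$ is the one familiar from other extremal
thresholds~\cite{mrt,aku,gp}. Thus Type I behaviour does occur outside the
magnetic ansatz, and no single mass gap holds for all families of spherically
symmetric EYM data.

The result has three limitations. First, it needs a large electric charge, and
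we have not estimated how large. It neither proves that $X_1$ is critical nor
contradicts universality within the magnetic ansatz. Second, we do not claim
that the threshold survives generic perturbations of the family, so there is no
conflict with the simulations of~\cite{mr}. Third, for $M\ge L$ the slice
$\Sigma$, although free of trapped spheres, already meets the black hole
region. In contrast with the Vlasov solutions of~\cite{ku}, we do not control
the past. Whether the same threshold can be reached with Yang-Mills waves sent
in from past null infinity remains open.

\end{document}
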